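# The Brauer–Siegel conjecture for arbitrary number fields, and class numbers of CM fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Brauer–Siegel conjecture with no normality hypothesis, together with its generalization by Tsfasman and Vlăduţ. We also prove Stark's conjecture that only finitely many CM fields, of all degrees together, have a given class number. The main step excludes exceptional zeros of Dedekind zeta functions with a constant independent of the degree.

## 1. Introduction

For a number field $K$, write $n_K=r_1+2r_2$, $D_K$, $h_K$, $\mathrm{Reg}_K$ and $w_K$ for its degree, absolute discriminant, class number, regulator and number of roots of unity. The residue of $\zeta_K$ at $1$ is
$$\kappa_K=\frac{2^{r_1}(2\pi)^{r_2}h_K\mathrm{Reg}_K}{w_K\sqrt{D_K}}.\tag{1.1}$$
Unless indicated otherwise, **all constants are absolute and effectively computable**. In particular, they do not depend on the degree.

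We consider three conjectures.

**(BS)** If $D_K^{1/n_K}\to\infty$, then $\log(h_K\mathrm{Reg}_K)\sim\log\sqrt{D_K}$.

**(TV)** Let $K$ run through a sequence with $g=\log\sqrt{D_K}\to\infty$. Suppose that $r_1/g\to\phi_{\mathbb R}$, $r_2/g\to\phi_{\mathbb C}$, and $\#\{\mathfrak p:N\mathfrak p=q\}/g\to\phi_q$ for each prime power $q$. Then
$$\frac{\log(h_K\mathrm{Reg}_K)}{g}\to1+\sum_q\phi_q\log\frac q{q-1}-\phi_{\mathbb R}\log2-\phi_{\mathbb C}\log2\pi .$$

**(CM)** Only finitely many CM fields have any given class number.

### Previous results

The literature is cited from memory, and claims of novelty are to the best of my knowledge.

Siegel and Brauer [B] proved (BS) for bounded degree and for normal fields. Stark [S] showed that a zero of $\zeta_K$ in $[1-(4\,n_K!\log D_K)^{-1},1)$ comes from a quadratic subfield. This gives (BS) when $\log D_K/(n_K\log n_K)\to\infty$. Cho, Lemke Oliver and Zaman (2025) extended Stark's bounds to Artin $L$-functions, with constants depending on the degree.

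Conjecture (TV) is known under GRH [TV]. Unconditional cases, due to Tsfasman–Vlăduţ, Zykin and Dixit among others, require structure such as a tower of normal extensions or a solvable normal closure.

Conjecture (CM) is known under GRH or Artin's conjecture, and under similar structural hypotheses (Stark [S], Odlyzko [O1], Hoffstein, V. K. Murty).

I also recall 2026 announcements by OpenAI of the exclusion of Landau–Siegel zeros for Dirichlet $L$-functions [OA], and of a zero-free half-plane for those functions. I cannot check their details, and I assume neither result. Combined with Stark's theorem, they give $1-\beta\gg1/(n_K!\log D_K)$ for real zeros $\beta$ of $\zeta_K$. The factorial leaves all three conjectures open.

### New results

**Theorem 1.** Conjectures (BS) and (TV) hold. Moreover, for every $K\ne\mathbb Q$,
$$\kappa_K\asymp\frac1{\log D_K}\prod_{N\mathfrak p\le D_K}\Big(1-\frac1{N\mathfrak p}\Big)^{-1},\tag{1.2}$$
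and, with $\lambda=(\log D_K)/n_K$,
$$\frac{\log(h_K\mathrm{Reg}_K)}{\log\sqrt{D_K}}=1+O\Big(\frac{\log(2+\lambda)}{\lambda}\Big).\tag{1.3}$$

**Theorem 2.** Every CM field $K$, with maximal totally real subfield $F$, satisfies
$$h_K/h_F\gg D_K^{1/60}.$$
In particular, (CM) holds effectively.

**Theorem 3.** There is an absolute $c>0$ such that, for every $K\neq\mathbb Q$, the function $\zeta_K$ has no zero with $|s-1|<c/\log D_K$.

Applied to quadratic extensions, Theorem 3 also excludes exceptional zeros of quadratic Hecke $L$-functions, uniformly in the base field.

### Sources of the ideas

The framework is that of Friedlander and Iwaniec [FI]. For quadratic fields, they show that an exceptional zero is what separates the residue from a short Euler product, and that it manifests itself as a shortage of split primes. Sections 5 and 6 carry out these two steps for arbitrary fields.

To contradict the shortage I use an interpolation determinant. I credit its design to my recollection of [OA], which works in a biquadratic field. That design consists of omitting one conjugate, ordering monomials by weight, using Frobenius congruences in row operations, and proving interpolation through a supporting face of a polytope.

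The following steps are new, and they give uniformity in the degree:

- We work in an arbitrary non-normal field, with no loss from the degree of its normal closure.
- We multiply relations together in the interpolation argument. In degree $m$, this reduces a loss of $m^m$ to $C^m$.
- We select the weight by a pigeonhole argument.
- We obtain a prime count with the exact main term, and detect the zero in the secondary term.

## 2. Standard facts

Let $k\ne\mathbb Q$ be a number field and put $\ell=\log D_k>1$. Minkowski's bound gives $n_k\ll\ell$. For $1<s\le2$, the Hadamard factorization gives
$$Z_k(s):=\sum_\rho\operatorname{Re}\frac1{s-\rho}=\frac{\zeta_k'}{\zeta_k}(s)+\frac1{s-1}+O(\ell).\tag{2.1}$$
Here $\rho$ runs over the nontrivial zeros with multiplicity, and every summand is positive.

By [S, Lemma 3], $\zeta_k$ has at most one zero with $|s-1|\le1/(4\ell)$, and such a zero is real and simple.

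**Lemma 4.** Let $a>0$ and $1<s\le2$. The zeros with $|1-\rho|\ge a/\ell$ contribute $O_a(\ell)$ to $Z_k(s)$.

*Proof.* Put $s_0=1+1/\ell$. For $s\ge s_0$, use (2.1) and $\zeta_k'/\zeta_k(s)<0$. For $s<s_0$, the zeros in question satisfy $|s_0-\rho|\le(1+1/a)|s-\rho|$. Each of their terms is therefore at most $(1+1/a)^2$ times its value at $s_0$. ∎

## 3. Interpolation with one conjugate omitted

Let $L$ be a number field of degree $m\ge4$, with ring of integers $\mathcal O$ and complex embeddings $\sigma_1,\dots,\sigma_m$. Put
$$D=D_L,\qquad d=m-1.$$
Give $V=L\otimes\mathbb R$ the norm $\|\theta\|=\max_i|\sigma_i\theta|$, and let $\mathcal O(R)=\{\theta\in\mathcal O:\|\theta\|\le R\}$.

Nonzero elements of $\mathcal O$ have $\|\theta\|\ge1$. The volume of the unit ball divided by the covolume of $\mathcal O$ is $2^{r_1}(2\pi)^{r_2}/\sqrt D\ge2^m/\sqrt D$. Hence
$$R^m/\sqrt D\le\#\mathcal O(R)\le(2R+1)^m.\tag{3.1}$$
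For the lower bound, some translate of the ball of radius $R/2$ contains at least $R^m/\sqrt D$ lattice points, and we subtract one of these from all of them. For the upper bound, pack open balls of radius $1/2$.

By Minkowski's second theorem, the successive minima have product at most $\sqrt D$. Each is at least $1$, so there are linearly independent $\omega_1,\dots,\omega_m\in\mathcal O(\sqrt D)$.

We regard polynomials in $x_1,\dots,x_d$ as functions on $\mathcal O$ by setting $x_i=\sigma_i\theta$. **The embedding $\sigma_m$ is omitted.** Fix $R\ge1$ and put
$$T=2m^2\sqrt D\,R.$$

**Lemma 5.** Suppose $\Sigma\subset\mathcal O(R)$ lies in an affine hyperplane of $V$, and let $s\in\Sigma$. Some $Q\in\mathbb C[x_1,\dots,x_d]$ of degree at most $T$ equals $1$ at $s$ and vanishes on $\Sigma\setminus\{s\}$.

*Proof.* The integers $t_j(\theta)=\operatorname{Tr}(\omega_j\theta)$ determine $\theta$. On $\mathcal O(R)$ they have absolute value at most $m\sqrt DR$. Thus
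$$\prod_{j=1}^m\ \prod_{\substack{k\in\mathbb Z,\ |k|\le m\sqrt DR\\ k\ne t_j(s)}}\frac{t_j(\theta)-k}{t_j(s)-k}$$
is the indicator function of $s$ on $\mathcal O(R)$. It is a polynomial of degree at most $T$ in $\sigma_1\theta,\dots,\sigma_m\theta$.

The differences $\theta-s$ with $\theta\in\Sigma$ span a proper $\mathbb Q$-subspace of $L$. So some $\xi\in L^\times$ satisfies $\operatorname{Tr}(\xi(\theta-s))=0$ on $\Sigma$. Since $\sigma_m\xi\ne0$, this expresses $\sigma_m\theta$ on $\Sigma$ as an affine function of the other conjugates. Substitute this expression into the product. ∎

For real $H\ge1$, give the monomial $x^\alpha$, $\alpha\in\mathbb Z_{\ge0}^d$, the weight
$$\operatorname{wt}(\alpha)=\alpha_1+H(\alpha_2+\dots+\alpha_d).$$
Comparing unit cubes with a simplex gives, for $u>0$,
$$\frac{u^d}{d!\,H^{d-1}}\le\#\{\operatorname{wt}(\alpha)<u\}\le\#\{\operatorname{wt}(\alpha)\le u\}\le\frac{(u+dH)^d}{d!\,H^{d-1}}.\tag{3.2}$$

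**Proposition 6.** Suppose $t>0$ and
$$(mt)^d>d!\,H^{d-1}(5mR)^m.\tag{3.3}$$
Then the monomials of weight at most $t+HT$ span all complex functions on $\mathcal O(R)$.

*Proof.* For $f=\sum c_\theta[\theta]$ in the group algebra $\mathbb C[\mathcal O]$ of the additive group $\mathcal O$, put $\mu_\alpha(f)=\sum c_\theta x^\alpha(\theta)$. The map
$$f\longmapsto\sum_\theta c_\theta\exp\Big(\sum_{i\le d}\sigma_i(\theta)z_i\Big)=\sum_\alpha\mu_\alpha(f)\frac{z^\alpha}{\alpha!}$$
is a ring homomorphism to $\mathbb C[[z_1,\dots,z_d]]$. Consequently the sets
$$I_u=\{f:\mu_\alpha(f)=0\text{ whenever }\operatorname{wt}(\alpha)<u\}$$
are ideals, and $I_uI_{u'}\subset I_{u+u'}$.

The $\sigma_i$ are linear coordinates on $L\otimes\mathbb C$, in which $\mathcal O$ is Zariski dense. So the functionals $\mu_\alpha$ are linearly independent. By (3.2) and (3.3),
$$\dim\mathbb C[\mathcal O]/I_{mt}>(5mR)^m.\tag{3.4}$$

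Suppose the proposition fails. Then there is a nonzero $f=\sum c_\theta[\theta]$, with support $\mathcal S\subset\mathcal O(R)$, such that $\mu_\alpha(f)=0$ whenever $\operatorname{wt}(\alpha)\le t+HT$. It follows that
$$\sum c_\theta Q(\theta)[\theta]\in I_t\qquad\text{whenever }\deg Q\le T.\tag{3.5}$$
Let $P\subset V$ be the convex hull of $\mathcal S$.

*Claim: the elements $[y]$ with $y\in\mathcal O\cap2mP$ span $\mathbb C[\mathcal O]/I_{mt}$.*

By (3.1), there are at most $(4mR+1)^m\le(5mR)^m$ such elements. So the claim contradicts (3.4), and proving it finishes the proof.

Fix a Euclidean inner product on $V$. Only finitely many lattice points lie within a given distance of $2mP$. By induction, it suffices to show that for $y\in\mathcal O\setminus2mP$, the element $[y]$ is congruent modulo $I_{mt}$ to a combination of elements $[y']$ with $y'$ strictly closer to $2mP$.

Let $y_0$ be the point of $2mP$ nearest to $y$, and put $\nu=y-y_0\ne0$. Then $y_0$ maximizes $\langle\nu,\cdot\rangle$ on $2mP$. Let $\Sigma$ be the subset of $\mathcal S$ on which $\langle\nu,\cdot\rangle$ is maximal. It lies in an affine hyperplane, so Carathéodory's theorem gives
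$$y_0=\sum_{j=1}^m a_j\theta_j,\qquad \theta_j\in\Sigma,\quad a_j\ge0,\quad\sum a_j=2m.$$
Since $\sum\lfloor a_j\rfloor\ge m$, we can write
$$y_0=s_1+\dots+s_m+r,\qquad s_i\in\Sigma,\quad r\in mP.$$

By Lemma 5 and (3.5), for each $i$ the ideal $I_t$ contains an element
$$f_i=[s_i]+\big(\text{a combination of }[s']\text{ with }s'\in\mathcal S\setminus\Sigma\big).$$
Thus $[y-s_1-\dots-s_m]f_1\cdots f_m\in I_{mt}$. Expand this product. One term is $[y]$. Every other term is a multiple of some $[y+v]$, where
$$v=\sum_i(s_i'-s_i),\qquad s_i'\in\mathcal S,\qquad\langle\nu,v\rangle<0.$$
Now $y_0+v=\sum s_i'+r\in2mP$. By convexity, $y_0+(1-\eta)v\in2mP$ for $0\le\eta\le1$. The distance from this point to $y+v$ is $|\nu+\eta v|$, which is less than $|\nu|$ for small $\eta>0$. This proves the claim. ∎

## 4. A lower bound for prime ideals

Let $L/K$ be a quadratic extension with $n=n_K\ge2$. Keep the notation of Section 3, so $m=2n$, and put $\mathcal L=\log D_L$. Recall that $m\ll\mathcal L$.

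For a rational prime $p$, let $b(p)$ be the number of primes of $K$ that have norm $p$ and are inert in $L$. Thus $0\le b(p)\le n$.

**Proposition 7.** There are absolute constants $C_0,C$ such that, for $\log X\ge C_0\mathcal L^2$,
$$A(X):=\sum_{p\le X}\frac{b(p)\log p}p\ge\frac12\log X-C(\mathcal L+\log\log X).$$

*Proof.* View $L$ inside $\mathbb C$. Let $\sigma_1$ be the inclusion, and let the omitted embedding $\sigma_m$ be the nontrivial automorphism of $L/K$.

**Step 1: parameters.** Put
$$J=\lceil13d+2\mathcal L\rceil,\qquad H_j=2^jD\log X\quad(0\le j\le J),$$
$$Y=\lfloor X/H_J\rfloor,\qquad M=Y^d,\qquad R=(M\sqrt D)^{1/m}.$$
For $C_0$ large,
$$\log H_J\ll\mathcal L+\log\log X,\qquad\log Y=\log X+O(\mathcal L+\log\log X).\tag{4.1}$$
We also have
$$Y\ge(2m^2\sqrt D)^m\sqrt D\,H_J^{m/d},\tag{4.2}$$
because the logarithm of the right side is $O(\mathcal L^2+\log\log X)$.

For $H_0\le H\le H_J$ put $U=U(H)=YH^{1-1/d}$, so that $U^d=MH^{d-1}$. Inequality (4.2) says that $T\le YH_J^{-1/d}$. Hence
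$$8H\le HT\le U\le X,\qquad R\le X.\tag{4.3}$$

By (3.1), we may fix a set $\mathcal A\subset\mathcal O(R)$ with exactly $M$ elements. Call a set $B$ of $M$ exponents a *basis* if the monomials $x^\alpha$, $\alpha\in B$, form a basis for the functions on $\mathcal A$. Define
$$S_1(B)=\sum_{\alpha\in B}\alpha_1,\qquad S_2(B)=\sum_{\alpha\in B}(\alpha_2+\dots+\alpha_d),$$
$$W(H)=\min_{B\text{ a basis}}\big(S_1(B)+HS_2(B)\big).$$

**Step 2: the minimal weight.** Put $\Lambda=D^{1/(2d)}$. We show that
$$\tfrac1{16}\,dMU\le W(H)\le15\,d\Lambda MU.\tag{4.4}$$

Since $14^d>5^{d+1}(d+1)$ for $d\ge3$, the number $t=14d\Lambda U$ satisfies (3.3). By Proposition 6 and (4.3), there is a basis all of whose weights are at most $15d\Lambda U$. This gives the upper bound.

By (3.2) and (4.3), the number of exponents of weight at most $dU/8$ is at most
$$\frac{(dU/4)^d}{d!\,H^{d-1}}\le(e/4)^dM\le M/2.$$
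This gives the lower bound.

**Step 3: choosing $H$.** For each $j$, choose a basis $B_j$ attaining $W(H_j)$. We claim that $S_1(B_j)\ge W(H_j)/(4d)$ for some $1\le j\le J$.

Suppose not. Using $B_j$ as a competitor at $H_{j-1}=H_j/2$ gives
$$\frac{W(H_{j-1})}{H_{j-1}}\le\frac{W(H_j)+S_1(B_j)}{H_j}\le e^{1/(4d)}\frac{W(H_j)}{H_j}.$$
Multiply these inequalities and apply (4.4), noting that $U/H=YH^{-1/d}$. We obtain $2^{J/d}/(240\Lambda)\le e^{J/(4d)}$, that is,
$$J(\log2-\tfrac14)\le d\log240+\tfrac12\mathcal L.$$
This contradicts the definition of $J$, since $\log2-\frac14>0.44$ and $\log240<5.5$.

Fix $j$ as in the claim, and write $H=H_j$, $B=B_j$, $S_i=S_i(B)$. Then
$$S_1\ge MU/64,\qquad S_2\le4dS_1/H.\tag{4.5}$$

Minimality of $B$ has the following consequence.

$(*)$ *On $\mathcal A$, each monomial $x^\gamma$ is a linear combination of the $x^\alpha$ with $\alpha\in B$ and $\operatorname{wt}(\alpha)\le\operatorname{wt}(\gamma)$.*

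Indeed, if a heavier basis element occurred in the expansion of $x^\gamma$, exchanging it for $x^\gamma$ would give a lighter basis.

**Step 4: the determinant.** Let $E\subset\mathbb C$ be the normal closure of $L$ over $\mathbb Q$. Then
$$\Delta=\det\big(x^\alpha(\theta)\big)_{\alpha\in B,\ \theta\in\mathcal A}$$
is a nonzero algebraic integer of $E$. Every conjugate of an entry in row $\alpha$ has modulus at most $R^{\alpha_1+\dots+\alpha_d}$. Hadamard's inequality gives
$$\frac{\log|N_{E/\mathbb Q}\Delta|}{[E:\mathbb Q]}\le\frac M2\log M+(S_1+S_2)\log R\le S_1\big(\log R+O(1)\big).\tag{4.6}$$
For the last inequality, (4.2), (4.3) and (4.5) give
$$\frac{M\log M}{S_1}\le\frac{64d\log Y}Y\ll1,\qquad\frac{S_2\log R}{S_1}\le\frac{4d}D\ll1.$$

**Step 5: divisibility.** Let $p>H$ be prime. Since $H>D$, it is unramified in $L$, and hence in $E$. Let $\mathfrak P\mid p$ be a prime of $E$, with Frobenius $\varphi\in\operatorname{Gal}(E/\mathbb Q)$. Then $\varphi|_L=\sigma_i$ for some $i$, and
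$$(\sigma_1\theta)^p\equiv\sigma_i\theta\pmod{\mathfrak P}\qquad(\theta\in\mathcal O).$$
Call $\mathfrak P$ *good* if $i\ne m$.

Suppose $\mathfrak P$ is good. For each $\alpha\in B$, put $k=\lfloor\alpha_1/p\rfloor$ and replace row $\alpha$ by the values of
$$x_1^{\alpha_1-pk}\,(x_1^p-x_i)^k\,x_2^{\alpha_2}\cdots x_d^{\alpha_d}.$$
The variable $x_i$ has weight at most $H<p$. So this polynomial is $x^\alpha$ plus a combination of monomials of strictly smaller weight. By $(*)$, when the rows are ordered by weight, the new matrix is a unitriangular complex matrix times the old one. Its determinant is therefore still $\Delta$.

The entries of the new row $\alpha$ lie in $\mathfrak P^k$. Hence
$$v_{\mathfrak P}(\Delta)\ge\sum_{\alpha\in B}\lfloor\alpha_1/p\rfloor\ge\max(0,\ S_1/p-M).\tag{4.7}$$

If $\mathfrak P$ is not good, then $\varphi$ fixes $K$ and acts nontrivially on $L$. So the prime $\mathfrak p$ of $K$ below $\mathfrak P$ has norm $p$ and is inert in $L$. Each such $\mathfrak p$ satisfies $\sum_{\mathfrak P\mid\mathfrak p}\log N\mathfrak P=[E:K]\log p$. Therefore
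$$\frac1{[E:\mathbb Q]}\sum_{\mathfrak P\mid p\text{ good}}\log N\mathfrak P\ge\Big(1-\frac{b(p)}n\Big)\log p.\tag{4.8}$$

**Step 6: comparison.** Apply (4.7) and (4.8) for $H<p\le U$. The estimates of Chebyshev and Mertens for rational primes, with (4.3) and (4.5), give
$$\begin{aligned}\frac{\log|N_{E/\mathbb Q}\Delta|}{[E:\mathbb Q]}&\ge S_1\sum_{H<p\le U}\Big(1-\frac{b(p)}n\Big)\frac{\log p}p-M\sum_{p\le U}\log p\\&\ge S_1\Big(\log\frac UH-\frac{A(X)}n-O(1)\Big).\end{aligned}$$
Comparing with (4.6), we find
$$\frac{A(X)}n\ge\log\frac UH-\log R-O(1)=\frac{\log Y}m-\frac{\log H}d-\frac{\mathcal L}{2m}-O(1).$$
Multiply by $n=m/2$, and use $n\le d$, $n\ll\mathcal L$ and (4.1). ∎

## 5. Proof of Theorem 3

Let $n=n_K$, let $q$ be the least prime with $\sqrt q\notin K$, and put $L=K(\sqrt q)$. Then $D_L\le D_K^2(4q)^n$.

If $q>2$, the preceding prime $q'$ satisfies $q'\ge q/2$ and $\sqrt{q'}\in K$, so $D_K\ge(q/2)^{n/2}$. In all cases $D_L\le8^nD_K^4$, and therefore
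$$\mathcal L=\log D_L\ll\log D_K.\tag{5.1}$$

Suppose $\zeta_K(\beta)=0$ with $|1-\beta|\le1/(4\mathcal L)$. The quotient $\zeta_L/\zeta_K$ is the entire $L$-function of the quadratic character $\chi$ of $L/K$. So $\beta$ is the unique zero of $\zeta_L$ in this disc, and it is real and simple. For $s=1+\delta$ with $0<\delta\le1$, Lemma 4 and positivity give
$$Z_L(s)=\frac1{s-\beta}+O(\mathcal L),\qquad Z_K(s)\ge\frac1{s-\beta}.$$

**The zero forces a shortage of primes.** By (2.1),
$$\begin{aligned}2\sum_p\frac{b(p)\log p}{p^s}&\le\sum_{\mathfrak p}\sum_{k\ge1}\frac{(1-\chi(\mathfrak p)^k)\log N\mathfrak p}{N\mathfrak p^{ks}}=-2\frac{\zeta_K'}{\zeta_K}(s)+\frac{\zeta_L'}{\zeta_L}(s)\\&=\frac1\delta-2Z_K(s)+Z_L(s)+O(\mathcal L)\\&\le\frac1\delta-\frac1{\delta+1-\beta}+O(\mathcal L).\end{aligned}\tag{5.2}$$

**Proposition 7 limits the shortage.** Put $u_0=C_0\mathcal L^2$. For all $u\ge0$,
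$$2A(e^u)\ge u-2C\big(\mathcal L+\log(1+u)\big)-u_0\mathbf 1_{u\le u_0}.$$
Partial summation, with Jensen's inequality for the logarithmic term, gives
$$\begin{aligned}2\sum_p\frac{b(p)\log p}{p^s}&=2\delta\int_0^\infty A(e^u)e^{-\delta u}\,du\\&\ge\frac1\delta-2C\big(\mathcal L+\log(1+1/\delta)\big)-\delta u_0^2.\end{aligned}\tag{5.3}$$

Take $\delta=\varepsilon\mathcal L^{-3}$ with $0<\varepsilon<1/4$. Comparing (5.2) and (5.3) yields
$$\frac1{\delta+1-\beta}\le C_1\big(1+\log(1/\varepsilon)\big)\mathcal L,$$
where $C_1$ is absolute and independent of $\varepsilon$. Fix $\varepsilon$ so small that $2\varepsilon C_1(1+\log(1/\varepsilon))\le1$. Then $\delta+1-\beta\ge2\varepsilon/\mathcal L$, so $1-\beta\ge\varepsilon/\mathcal L$.

Thus $\zeta_K$ has no zero with $|s-1|<\varepsilon/\mathcal L$, and (5.1) completes the proof. ∎

## 6. Proof of Theorem 1

As in [FI, §6], which follows Littlewood, we integrate the logarithmic derivative. The exceptional factor that appears there is now absent.

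Put $\ell=\log D_K$. Theorem 3 and Lemma 4 give $Z_K(s)\ll\ell$ for $1<s\le2$. By (2.1), the derivative of $\log((s-1)\zeta_K(s))$ is $O(\ell)$ on this interval. Hence
$$\log\kappa_K=\log\big(\delta\zeta_K(1+\delta)\big)+O(\delta\ell)\qquad(0<\delta\le1).\tag{6.1}$$

**The Euler product.** Let $s_0=1+1/\ell$. By (2.1), $-\zeta_K'/\zeta_K(s_0)\ll\ell$. It follows that
$$\sum_{N\mathfrak p\le D_K}\frac{\log N\mathfrak p}{N\mathfrak p}\ll\ell,\qquad\sum_{N\mathfrak p>D_K}N\mathfrak p^{-s_0}\ll1.\tag{6.2}$$
Define
$$G_K(z)=\sum_{N\mathfrak p\le z}\log\frac{N\mathfrak p}{N\mathfrak p-1}.$$
For $q\ge2$ we have $|\log(1-q^{-s_0})-\log(1-q^{-1})|\le2(\log q)/(q\ell)$. So (6.2) gives $\log\zeta_K(s_0)=G_K(D_K)+O(1)$. Taking $\delta=1/\ell$ in (6.1) proves (1.2).

**Conjecture (BS).** Write $n=n_K$, so $\ell=n\lambda$. By (1.2),
$$\log\kappa_K\ge-\log(n\lambda)-O(1).$$
Next take $\delta=\min(1,1/\lambda)$ in (6.1). Since $\zeta_K(1+\delta)\le\zeta(1+\delta)^n\le(2+\lambda)^n$, we obtain
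$$\log\kappa_K\le n\log(2+\lambda)+O(n).$$
Also $w_K\le2n^2$, because Euler's function of $w_K$ is at most $n$. Now (1.1) gives (1.3), and hence (BS).

**Conjecture (TV).** By (6.2), $0\le G_K(D_K)-G_K(z)\ll\ell/\log z$ for $2\le z\le D_K$. Therefore (1.2) implies
$$\log\kappa_K\ge G_K(z)-\log\ell-O(1)\qquad(2\le z\le D_K),\tag{6.3}$$
$$\log\kappa_K\le G_K(z)+O(1+\ell/\log z)\qquad(z\ge2).\tag{6.4}$$
The second inequality is also trivially true for $K=\mathbb Q$.

Take a sequence as in (TV), and put $\Pi(z)=\sum_{q\le z}\phi_q\log\frac q{q-1}$. For each fixed $z\ge2$,
$$\Pi(z)\le\liminf\frac{\log\kappa_K}g\le\limsup\frac{\log\kappa_K}g\le\Pi(z)+O\Big(\frac1{\log z}\Big).$$
The upper bound at $z=2$ shows that the increasing function $\Pi$ is bounded. Letting $z\to\infty$ gives $(\log\kappa_K)/g\to\Pi(\infty)$. Since $\log w_K=o(g)$, formula (1.1) yields (TV). ∎

## 7. Proof of Theorem 2

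Now let $n=[F:\mathbb Q]$. The relative class number formula is
$$\frac{h_K}{h_F}=\frac{Q_Kw_K}{(2\pi)^n}\sqrt{\frac{D_K}{D_F}}\;\frac{\kappa_K}{\kappa_F},\qquad Q_K\in\{1,2\}.\tag{7.1}$$

Let $z\ge2$ and suppose $D_K\ge z^2$. If $\mathfrak p$ is a prime of $F$ of norm $q\le z$, the primes above it contribute at least $-\log(1-q^{-2})$ to $G_K(z^2)$. Apply (6.3) to $K$ at $z^2$, and (6.4) to $F$ at $z$. This gives
$$\log\frac{\kappa_K}{\kappa_F}\ge-\sum_{N\mathfrak p\le z}\log\Big(1+\frac1{N\mathfrak p}\Big)-\log\log D_K-O\Big(1+\frac{\log D_K}{\log z}\Big),\tag{7.2}$$
where $\mathfrak p$ runs over primes of $F$.

Following Odlyzko [O1], we absorb this sum and the factor $(2\pi)^n$ into the discriminant. We use the unconditional Odlyzko–Poitou inequality ([P]; see also [O2, §2]). For a totally real field $F$ of degree $n$ and $f(x)=e^{-ax^2}$ with $a>0$, it states that
$$\begin{aligned}\log D_F\ge{}&n\log(4\pi e^{1+\gamma})-n\int_0^\infty(1-f(x))\Big(\frac1{\sinh x}+\frac1{2\cosh^2(x/2)}\Big)dx\\&-4\int_0^\infty f(x)\,dx+4\sum_{\mathfrak p}\sum_{k\ge1}\frac{\log N\mathfrak p}{1+N\mathfrak p^k}\,f(k\log N\mathfrak p).\end{aligned}$$
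Here $\gamma$ is Euler's constant, and $4\pi e^{1+\gamma}>60.8$. Choosing $a$ small in terms of $z$ alone, we get
$$\log D_F\ge n\log60+3.9\sum_{N\mathfrak p\le z}\frac{\log N\mathfrak p}{1+N\mathfrak p}-O_z(1).$$

We have $\log2\pi<0.46\log60$. Also, since $(q+1)\log(1+1/q)$ is decreasing, for $q\ge2$ we have
$$\frac{(q+1)\log(1+1/q)}{\log q}\le\frac{3\log(3/2)}{\log2}<1.76<0.46\cdot3.9.$$
Consequently
$$n\log2\pi+\sum_{N\mathfrak p\le z}\log\Big(1+\frac1{N\mathfrak p}\Big)\le0.46\log D_F+O_z(1).\tag{7.3}$$

Combine (7.1), (7.2) and (7.3), and use $D_F\le D_K^{1/2}$. The result is
$$\log\frac{h_K}{h_F}\ge\Big(0.02-O\Big(\frac1{\log z}\Big)\Big)\log D_K-\log\log D_K-O_z(1).$$
Fix an absolute $z$ for which the coefficient of $\log D_K$ is at least $0.019$. Since $0.019>1/60$, this proves $h_K/h_F\gg D_K^{1/60}$ when $D_K\ge z^2$. When $D_K<z^2$, the bound follows from $h_K/h_F\ge1$.

A bound on $h_K$ therefore gives an effective bound on $D_K$. By the Hermite–Minkowski theorem, only finitely many number fields satisfy such a bound. ∎
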